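# Planar transportation cost has cotype 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lipschitz-free space over the Euclidean plane has cotype 2. This answers a question of Bourgain from 1986: the Wasserstein-1 space over the plane is not universal for finite metric spaces. The same holds, with one absolute constant, for all weighted planar graphs. These free spaces also satisfy Grothendieck's theorem.

## 1. Introduction

The *Lipschitz-free* (or *transportation cost*) space $\mathcal F(M)$ of a metric space $M$ is the completion of the finitely supported signed measures of total mass zero under the norm $\|\mu\|=\sup\{\langle\mu,f\rangle:\operatorname{Lip}f\le1\}$. For probability measures, $\|\mu-\nu\|$ is the Wasserstein-1 distance.

A Banach space has *cotype $q$* if $(\sum\|x_i\|^q)^{1/q}\le C\,\mathbb E\|\sum\varepsilon_ix_i\|$, where the $\varepsilon_i$ are independent uniform signs. It has finite cotype exactly when it does not contain the spaces $\ell_\infty^n$ uniformly.

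Bourgain [B] proved that $\mathcal F(\ell_1)$ has no finite cotype, and asked whether $\operatorname{Lip}([0,1]^2)^*$, equivalently $\mathcal F(\mathbb R^2)$, has finite cotype. Andoni, Naor and Neiman [ANN] call this a "remarkably stubborn open problem". They explain that it is equivalent to asking whether the Wasserstein-1 space over $\mathbb R^2$ fails to contain all finite metric spaces with bounded distortion.

The best previous results known to me are these.

* $\mathcal F(\mathbb R^n)$ is weakly sequentially complete [CDW], has property (V\*) [KP], and has the Dunford–Pettis property [M]. These results build on work of Bourgain. They exclude $c_0$, but not the spaces $\ell_\infty^n$.
* Cotype cannot be obtained by embedding into $L_1$. Naor and Schechtman [NS], following Kislyakov, showed that $\mathcal F(\mathbb R^2)$ does not embed there. For the $n\times n$ grid the distortion is $\Theta(\log n)$ [GO].
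* Free spaces over diamond graphs have cotype 2 [Q].
* Free spaces over snowflaked metrics have finite cotype [U].

Call a metric space *planar* if each finite subset embeds isometrically in a finite planar graph with positive edge lengths. Diamond graphs are planar. So is $\mathbb R^2$: draw all segments between the given points and make the crossings vertices.

**Theorem 1.** There is an absolute constant $C$ such that, for every planar metric space $M$ and all $\mu_1,\dots,\mu_k\in\mathcal F(M)$,
$$\Big(\sum_i\|\mu_i\|^2\Big)^{1/2}\le C\,\mathbb E\Big\|\sum_i\varepsilon_i\mu_i\Big\|.$$
Moreover, every bounded operator $T:\mathcal F(M)\to\ell_2$ is 1-summing, with $\pi_1(T)\le C\|T\|$.

Cotype passes to biduals, so this answers Bourgain's question, with the best possible exponent. The case of $\mathbb R^n$, $n\ge3$, is not settled here.

Theorem 1 follows from an inequality for electrical networks. Orient the edges of a graph and write $df(e)$ for the increment of $f$ along $e$. A *flow for $\mu$* is a function $v$ on the edges with $\langle\mu,f\rangle=\sum_ev(e)\,df(e)$ for all $f$.

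**Theorem 2.** Let $G$ be a finite simple planar graph with conductances $c_e>0$. For each $\varepsilon\in\{\pm1\}^k$ let $v_\varepsilon$ be a flow for $\sum\varepsilon_i\mu_i$, and put $a_e=\mathbb E|v_\varepsilon(e)|$. Then, for all $f_1,\dots,f_k$,
$$\sum_i\langle\mu_i,f_i\rangle\le C\Big(\sum_{i,e}c_e\,df_i(e)^2\Big)^{1/2}\Big(\sum_e\frac{a_e^2}{c_e}\Big)^{1/2},$$
with $C$ absolute.

*Proof of Theorem 1.* Free spaces of subsets are isometric subspaces, so we may assume that $M$ is a finite planar graph with edge lengths $d_e$. Choose optimal flows, so that $\sum d_ea_e=\mathbb E\|\sum\varepsilon_i\mu_i\|$, and let $c_e\downarrow a_e/d_e$. For every 1-Lipschitz map $(f_i):M\to\ell_2^k$, Theorem 2 gives
$$\sum_i\langle\mu_i,f_i\rangle\le C\,\mathbb E\Big\|\sum_i\varepsilon_i\mu_i\Big\|.$$
Taking $f_i$ to be $t_i$ times a norming function for $\mu_i$, with $\sum t_i^2=1$, proves cotype 2.

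By Hahn–Banach, the same inequality gives $C$-Lipschitz functions $F_\varepsilon$ with $f_i=\mathbb E\,\varepsilon_iF_\varepsilon$. By Bessel's inequality, $\sum_i\langle\mu,f_i\rangle^2\le\mathbb E\langle\mu,F_\varepsilon\rangle^2$ for all $\mu$. Thus $\pi_2(T)\le C\|T\|$ for every $T:\mathcal F(M)\to\ell_2$. By Maurey's theorem, $\pi_1$ and $\pi_2$ are equivalent for operators on a space of cotype 2, with a constant depending only on the cotype constant [DJT, Ch. 11]. ∎

**Method and credit.** Majhi, Mitra and Virk [MMV] show that, for coarse embeddings, covers by tents of bounded multiplicity, stacked over all scales, can replace the doubling property. We use analogous covers for the energy of a weighted planar network.

Tutte's embedding and the Maxwell–Cremona correspondence turn the network into a convex function; compare [BCLR]. Its sections need not be doubling, so the theory of [CG] does not apply. We construct tents of bounded multiplicity anyway (§3) and stack them in a tree (§4). We then expand every function in these tents (§5), using Widman's hole-filling [W] to obtain an estimate of Dorronsoro type [D]. Khintchine's inequality can then be applied one tent at a time (§6). The polynomial trick in that last step is adapted from Culiuc and Treil [CT].

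## 2. From networks to convex functions

Write $N[b]=b\cdot Nb$ and $N:g=\operatorname{tr}(Ng)$. Symmetric matrices are ordered as quadratic forms. The symbols $C$ and $\lesssim$ involve only absolute constants. The unit disc is $D$.

A *potential* is a smooth function $\varphi$ on $\mathbb R^2$ whose Hessian lies between two positive multiples of the identity. No constant in our estimates depends on these multiples. Put
$$A=\begin{pmatrix}\varphi_{22}&-\varphi_{12}\\-\varphi_{12}&\varphi_{11}\end{pmatrix},\qquad \mathcal E(u;X)=\int_XA[\nabla u],\qquad\mathcal E(u)=\mathcal E(u;\mathbb R^2).$$
Affine changes of variable, and replacing $\varphi$ by a positive multiple plus an affine function, multiply all the measures $A[\nabla u]\,dz$ by one constant.

Since $\operatorname{div}A=0$,
$$\int A\nabla u=0\quad\text{for compactly supported }u\in W^{1,1}.\tag{1}$$
Let $\ell$ be affine and positive on a bounded open set $\Omega$. Applying (1) to $u^2/\ell$, pairing with $\nabla\ell$ and using Cauchy–Schwarz gives Hardy's inequality:
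$$\int u^2\ell^{-2}A[\nabla\ell]\le4\,\mathcal E(u),\qquad u\in H_0^1(\Omega).\tag{2}$$

**Theorem 3.** Let $B_\varepsilon\ge0$ be smooth matrix fields with $\mathbb EB_\varepsilon\le A$. Let $v_\varepsilon,\mu_i,f_i$ be smooth and compactly supported, with $-\operatorname{div}v_\varepsilon=\sum\varepsilon_i\mu_i$. Then
$$\sum_i\int f_i\mu_i\lesssim\Big(\sum_i\mathcal E(f_i)\Big)^{1/2}\Big(\mathbb E\int(A+B_\varepsilon)^{-1}[v_\varepsilon]\Big)^{1/2}.$$

*Proof of Theorem 2 from Theorem 3.* After adding vertices, and edges of arbitrarily small conductance that carry no flow, we may assume that $G$ is a triangulation. Fix the three outer vertices at the corners of a triangle, and place every other vertex at the $c$-weighted average of its neighbours. By Tutte's theorem [T, F], this is a straight-line embedding.

At an outer vertex $x$, put $\tau_x=\sum_yc_{xy}(x-y)$. The three rays $x+t\tau_x$, $t>0$, avoid the triangle and each other. Let $\lambda_x$ be the measure $dt$ on such a ray. For an edge $e$ from $x$ to $y$, put $\tau_e=y-x$, and let $\lambda_e$ be the measure $dt$ on $x+t\tau_e$, $0\le t\le1$. Define
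$$A^0=\sum_ec_e\,\tau_e\otimes\tau_e\,\lambda_e+\sum_x\tau_x\otimes\tau_x\,\lambda_x,$$
$$B^0_\varepsilon=\sum_{a_e>0}\frac{c_e|v_\varepsilon(e)|}{a_e}\,\tau_e\otimes\tau_e\,\lambda_e,\qquad v^0_\varepsilon=\sum_ev_\varepsilon(e)\,\tau_e\,\lambda_e.$$
Equilibrium at the vertices says that $\operatorname{div}A^0=0$. Also $\mathbb EB^0_\varepsilon\le A^0$ and $-\operatorname{div}v^0_\varepsilon=\sum\varepsilon_i\mu_i$.

Mollify $A^0,B^0_\varepsilon,v^0_\varepsilon,\mu_i$ at scale $\eta$, and add $\eta I$ to the first. The resulting $A$ is symmetric, divergence-free, bounded and uniformly positive, so it comes from a potential. By Cauchy–Schwarz and Jensen, every continuous field $b$ satisfies
$$\Big(\int v_\varepsilon\cdot b\Big)^2\le\Big(\sum_e\frac{a_e|v_\varepsilon(e)|}{c_e}\Big)\int B_\varepsilon[b].$$
Taking $b=(A+B_\varepsilon)^{-1}v_\varepsilon$ gives $\mathbb E\int(A+B_\varepsilon)^{-1}[v_\varepsilon]\le\sum a_e^2/c_e$.

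Extend $f_i$ smoothly along the edges and rays. Make it constant near the vertices, almost linear on each edge, and slowly decaying to zero on each ray. This function extends to an element of $C_c^\infty(\mathbb R^2)$, and $\int A^0[\nabla f_i]$ can be made arbitrarily close to $\sum c_e\,df_i(e)^2$. Apply Theorem 3 and let $\eta\to0$. ∎

The rest of the paper proves Theorem 3.

## 3. Tents at one scale

### 3.1. Normalized coordinates

Let $V$ be the Legendre transform of $\varphi$. We use both $z$ and $p=\nabla\varphi(z)$ as coordinates. With $e_u=(D^2V)^{-1}[\nabla_pu]$,
$$A[\nabla u]\,dz=e_u\,dp,\qquad\operatorname{tr}A\,dz=\operatorname{tr}D^2V\,dp,\qquad A_{11}\,dz=dz_1\,dp_2.$$
Along a segment from $p^0$ to $p^1$, with corresponding endpoints $z^0,z^1$, Cauchy–Schwarz gives
$$|u(p^1)-u(p^0)|^2\le(p^1-p^0)\cdot(z^1-z^0)\int_0^1e_u\big(p^0+t(p^1-p^0)\big)\,dt.\tag{3}$$

For $x\in\mathbb R^2$ and $h>0$, let
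$$K(x,h)=\{p:V(p)-x\cdot p+\varphi(x)\le h\}.$$
The function defining this set is strictly convex with minimum $0$. Therefore:

(4) If $h<h'$, the interior of $K(x,h)$ contains a translate of $(h/h')K(x,h')$.

Let $m$ be the centroid of $K(x,h)$. A fixed multiple $\Gamma$ of its centred inertia ellipse satisfies $m+\Gamma\subset K(x,h)\subset m+2\Gamma$ [KLS, Thm. 4.1]. Both $m$ and $\Gamma$ depend continuously on $(x,h)$. Write $\Gamma=L\overline D$, where $L$ is upper triangular with positive diagonal entries $\lambda,w$. The *normalized coordinates at $(x,h)$* are
$$z'=L^T(z-x)/h,\qquad p'=L^{-1}(p-m),\qquad\varphi'=\big(\varphi(z)-\varphi(x)-m\cdot(z-x)\big)/h.$$
Let $W(x,h)=\{|z'|\le1\}=x+h\Gamma^\circ$. This ellipse has horizontal half-extent $r=h/\lambda$, and
$$z_1'=(z_1-x_1)/r,\qquad p_2'=(p_2-m_2)/w,\qquad A[\nabla u]\,dz=(w/r)\,A'[\nabla'u]\,dz'.$$

In these coordinates, dropping primes, $0\le V\le1$ on $D$. By convexity, $V(p)\ge\max(0,(|p|-2)/4)$ everywhere. Consequently
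$$\varphi(z)\ge|z|-1\ \text{ everywhere},\qquad\varphi\le\tfrac12\ \text{ on }|z|\le\tfrac14,\qquad|\nabla\varphi|\le12\ \text{ on }|z|\le\tfrac18.\tag{5}$$

**Lemma 4.** In normalized coordinates, let
$$\Sigma=\{|z_1|\le\tfrac1{20}\}\cap\{z_2\le\tfrac1{10}\text{ or }p_2\le\tfrac12\}\cap\{z_2\ge-\tfrac1{10}\text{ or }p_2\ge-\tfrac12\}.$$
Then $|p_2|\le12$ and $|z|\le C$ on $\Sigma$. For $u\in H^1_{\rm loc}$ the following hold.

(a) $\int_\Sigma\operatorname{tr}A\lesssim1$, and some constant $\bar u$ satisfies
$$\int_\Sigma|u-\bar u|^2\operatorname{tr}A\lesssim\mathcal E(u;|z|\le C,\ |p_2|\le12).$$

(b) For each interval $J\subset[-\frac12,\frac12]$, some constant $u_J$ satisfies
$$\int_{|z_1|\le1/20,\ p_2\in J}|u-u_J|^2A_{11}\lesssim\mathcal E(u;|z|\le C,\ p_2\in J).$$

*Proof.* By approximation we may take $u$ smooth. If $|z_1|\le\frac1{20}$ and $|p_2|\le\frac12$, then $|z|-1\le\varphi(z)\le\varphi(z_1,0)+p_2z_2$, so $|z|\le3$. Since $p_2$ increases with $z_2$, this and (5) give $|z_2|\le3$ and $|p_2|\le12$ on $\Sigma$. The inequalities $\varphi(z_1\pm\frac18,0)\ge\varphi(z)\pm p_1/8-p_2z_2$ then bound $p_1$ on $\Sigma$.

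Let $\Pi=[-\frac12,\frac12]^2$ in the $p$-plane. On $\Pi$, $z=\nabla V$ is bounded. Let $H$ be the union of the segments joining some $p^0\in\Pi$ to some $p^1\in\Pi\cup\nabla\varphi(\Sigma)$. At a point $p$ of such a segment, compare the tangent plane of $V$ with $V$ at $p^0+z/(4|z|)\in D$. Using monotonicity of $\nabla V$, we get
$$|z|/4\le1+z\cdot(p-p^0)\le1+z^1\cdot(p-p^0)\le C.$$
So $z$ and $p$ are bounded on $H$, and $|p_2|\le12$ there.

Let $\Pi_J=[-\frac12,\frac12]\times J$, and let $u_J$ be the $dp$-mean of $u$ on it. Averaging (3) over pairs of points of $\Pi_J$ gives
$$\int_{\Pi_J}|u-u_J|^2dp\lesssim\int_{\Pi_J}e_u\,dp.\tag{6}$$
Suppose a line meets $\Pi$ in length at least $\frac12$. Let $I\subset H$ be the smallest segment of the line containing its intersection with $\Pi\cup\nabla\varphi(\Sigma)$. By (3), for any constant $a$,
$$\sup_I|u-a|^2\lesssim\int_Ie_u\,ds+\int_{I\cap\Pi}|u-a|^2ds.\tag{7}$$
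Integrating (7) over the horizontal lines $p_2\in J$ and using (6) proves (b).

For (a), put $\bar u=u_{[-1/2,1/2]}$. If the line has unit direction $\nu$, then $\int_ID^2V[\nu]\,ds\lesssim1$, because $z$ is bounded on $I$. Hence $\int_I|u-\bar u|^2D^2V[\nu]\,ds$ is also bounded by a multiple of the right side of (7), with $a=\bar u$. Integrate both bounds over all lines meeting $\frac14D$. Through each point of $\nabla\varphi(\Sigma)$, the directions of these lines contain an arc of length $\gtrsim1$. The integral of $D^2V[\nu]$ over such an arc is $\gtrsim\operatorname{tr}D^2V$. With (6), this proves (a). ∎

### 3.2. A cover of multiplicity two

The next lemma cuts the disc along straight channels. The number of channels is not bounded, but the pieces overlap only in pairs.

**Lemma 5.** There is an absolute $\Lambda\ge5$ with the following property. For each potential there are affine functions $s_1,\dots,s_n$, $n\ge0$, such that no point of $D$ has $s_i\le3$ and $s_j\ge-3$ with $i<j$. For every $u\in H^1(\Lambda D)$:

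(a) $\displaystyle\sum_i\int_{D\cap\{|s_i|\le1\}}u^2A[\nabla s_i]\lesssim\mathcal E(u;\Lambda D)+\int_{\Lambda D}u^2\operatorname{tr}A$.

(b) There are constants $u_i$ and functions $\zeta_i\in H^1_0(2D)$, $0\le i\le n$, such that $\zeta_i=u-u_i$ on $D\cap\{s_i\ge-2,\ s_{i+1}\le2\}$ and
$$\sum_i\Big(\mathcal E(\zeta_i)+\int\zeta_i^2\operatorname{tr}A\Big)\lesssim\mathcal E(u;\Lambda D).$$

Here and below, conditions and factors involving $s_0$ or $s_{n+1}$ are omitted.

*Proof.* **Step 1: choosing a direction.** By continuity, choose $h_0$ so that $W_0=W(0,h_0)$ has short semiaxis $100$. Rotate so that its long semiaxis, of length $a$, is horizontal. If $a\le34000$, take $n=0$. The set $\Sigma$ at $(0,h_0)$ contains $5D$, so Lemma 4(a) and a cutoff give the result.

Suppose $a>34000$. Put $x_t=(0,t)$ for $|t|\le10$. In the normalized coordinates at $(0,h_0)$, the point $x_t$ has norm at most $\frac1{10}$. There the function $V(p)-x_t\cdot p+\varphi(x_t)$ is at most $2$ on $D$, and at least $\frac3{20}|p|-\frac32$ everywhere. So, with $\Gamma_0$ the ellipse at $(0,h_0)$, the set $K(x_t,2h_0)$ contains a translate of $\Gamma_0$, and $K(x_t,h_0)$ lies in a translate of $17\Gamma_0$.

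Let $\lambda_*(t,h)$ be the length of the longest horizontal chord of $K(x_t,h)$. The ratio $h/\lambda_*$ is continuous. It increases strictly in $h$ by (4), and ranges from $0$ to $\infty$ by the Hessian bounds. Thus the equation $h/\lambda_*=1000$ defines a continuous function $h(t)$. Since $\lambda_*(t,h_0)\le34h_0/a$, we have $h(t)\le h_0$.

By (4), the ellipse $\Gamma$ at $(x_t,h(t))$ contains $(h(t)/4h_0)\Gamma_0$. So $W(x_t,h(t))\subset x_t+4W_0$ has vertical half-extent at most $400$. Its horizontal half-extent lies in $[2000,4000]$, since $2\lambda\le\lambda_*\le4\lambda$.

For the normalized coordinates at $(x_t,h(t))$, write $m_t$ for $m_2$ and $w_t$ for $w$. Put $s_t=30z_2'$. This function increases with $z_2$, and the line $s_t=0$ passes through $x_t$ with slope at most $\frac15$ in absolute value. Let $Z=\{|z_1|\le5\}$ and define
$$J_t=[m_t-13w_t,\ m_t+13w_t],$$
$$\Sigma_t=Z\cap\{s_t\le3\text{ or }p_2\le m_t+w_t/2\}\cap\{s_t\ge-3\text{ or }p_2\ge m_t-w_t/2\}.$$
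Write $\mathsf e(J)=\mathcal E(u;\Lambda D\cap\{p_2\in J\})$, with $\Lambda$ a large absolute constant. Lemma 4 gives $\Sigma_t\subset\Lambda D\cap\{p_2\in J_t\}$ and
$$\int_{\Sigma_t}(\operatorname{tr}A+A[\nabla s_t])\lesssim w_t,\qquad\int_{\Sigma_t}|u-\bar u_t|^2(\operatorname{tr}A+A[\nabla s_t])\lesssim\mathsf e(J_t).\tag{8}$$
For intervals $J\subset[m_t-w_t/2,m_t+w_t/2]$ it also gives
$$\inf_{c\in\mathbb R}\int_{Z\cap\{p_2\in J\}}|u-c|^2\,dz_1dp_2\lesssim\mathsf e(J).\tag{9}$$

**Step 2: choosing the channels.** Select pairwise disjoint intervals $J_t$ greedily, each time taking $w_t$ within a factor $2$ of the infimum among those still available. By compactness the process stops. Relabel the selected parameters $1,\dots,n$ so that $m_1<\dots<m_n$; here $n\ge1$.

In $Z$, $s_i\le3$ implies $p_2\le\max J_i$, and $s_j\ge-3$ implies $p_2\ge\min J_j$. This proves the ordering property. Every $J_t$ meets a selected $J_i$ with $w_i\le2w_t$, so
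$$\min_i|m_t-m_i|\le39w_t.$$

We claim that (9) holds for $I=(m_i,m_{i+1})$, and for $I=(m_n,m_t)$ whenever $m_t>m_n$. By continuity, each $y\in I$ equals some $m_{t'}$. So (9) holds on the interval with centre $y$ and radius $\operatorname{dist}(y,\partial I)/100$.

Cover $I$ by a chain $(I_j)_{j\in\mathbb Z}$ of such intervals. Choose it with bounded multiplicity, with consecutive overlaps $\gtrsim|I_j|$, and with lengths decaying geometrically in $|j|$. The corresponding constants $c_j$ satisfy $|I_j||c_j-c_{j+1}|^2\lesssim\mathsf e(I_j)+\mathsf e(I_{j+1})$. Young's convolution inequality gives $\sum|I_j||c_j-c_0|^2\lesssim\mathsf e(I)$. This proves the claim.

**Step 3: choosing the constants.** Let $U_i=\{|z_1|\le4,\ s_i\ge-3,\ s_{i+1}\le3\}$. For $U_n$ add the condition $z_2\le4$, and for $U_0$ add $z_2\ge-4$. We find constants $u_i$ such that
$$\sum_{i=0}^n\int_{U_i}|u-u_i|^2A_{11}+\sum_{i=1}^nw_i\big(|\bar u_i-u_{i-1}|^2+|\bar u_i-u_i|^2\big)\lesssim\mathcal E(u;\Lambda D).\tag{10}$$

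For $0<i<n$, let $u_i$ be the constant given by (9) on $(m_i,m_{i+1})$. The set $Z\cap\{m_i<p_2<m_i+w_i/4\}$ lies in $\Sigma_i$ and has $dz_1dp_2$-measure $\gtrsim w_i$. Comparing (8) and (9) on this set gives
$$w_i|\bar u_i-u_i|^2\lesssim\mathsf e(J_i)+\mathsf e((m_i,m_{i+1})).$$
The same holds at the other end. Since
$$U_i\subset\Sigma_i\cup\{m_i<p_2<m_{i+1}\}\cup\Sigma_{i+1},$$
(8) and (9) also bound the integral over $U_i$. The intervals used have bounded overlap, so these bounds sum as required.

For $i=n$, let $+$ denote the parameter $t=10$. On $Z\cap\{z_2\le5\}$ we have $s_+<0$. So every point there with $p_2\ge m_+-w_+/2$ lies in $\Sigma_+$. There are three cases.

* If $m_n+w_n/4\le m_+-w_+/2$, repeat the preceding argument with $(m_n,m_+)$.
* If $p_2\le m_n+w_n/2$ throughout $U_n$, then $U_n\subset\Sigma_n$. Take $u_n=\bar u_n$.
* Otherwise $U_n\subset\Sigma_n\cup\Sigma_+$, and we take $u_n=\bar u_+$.

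In the third case, every level curve $p_2=y$ with $m_n+w_n/4\le y\le m_n+w_n/2$ meets $\{|z_1|\le4,\ z_2\le4\}$. Such a curve is a graph over the whole $z_1$-axis. It therefore has length at least $1$ in $Z\cap\{z_2\le5\}$, and that part lies in $\Sigma_n\cap\Sigma_+$. Since $\operatorname{tr}A\ge|\nabla p_2|$, the coarea formula gives $\int_{\Sigma_n\cap\Sigma_+}\operatorname{tr}A\ge w_n/4$. By (8), $w_n|\bar u_n-\bar u_+|^2\lesssim\mathcal E(u;\Lambda D)$, and the required bounds follow.

The case $i=0$ is symmetric. This proves (10).

**Step 4: conclusion.** Let $\rho$ be a fixed Lipschitz function equal to $0$ on $(-\infty,-3]$ and $1$ on $[-2,\infty)$. Put $y_i=\rho(s_i)\rho(-s_{i+1})(u-u_i)$. By (8) and (10),
$$\sum_i\int_{U_i}\big(A[\nabla y_i]+y_i^2A_{11}\big)\lesssim\mathcal E(u;\Lambda D).$$
Let $\chi(z_1)$ be a cutoff supported in $[-4,4]$ and equal to $1$ on $[-2,2]$. For $i\ge1$, the function $y_i^2\chi^2(4-z_2)_+$ is supported in $U_i$, where $|z|\le C$. Apply the second component of (1) to it. Cauchy–Schwarz yields
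$$\int_{z_2<4}y_i^2\chi^2A_{22}\lesssim\int_{U_i}\big(A[\nabla y_i]+y_i^2A_{11}\big).$$
For $i=0$, use $(4+z_2)_+$ instead. Multiplying $y_i$ by a cutoff equal to $1$ on $D$ and supported in $2D$ proves (b).

Finally, $\int_{\Sigma_i}A_{11}\gtrsim w_i$, so $w_i\bar u_i^2\lesssim\int_{\Sigma_i}u^2A_{11}+\mathsf e(J_i)$. The sets $\Sigma_i$ are disjoint, so (a) follows from (8). ∎

## 4. The tree of tents

Fix $R_0$ such that all the $f_i$ are supported in $R_0D$. Let $\delta>0$ be a small absolute constant, to be fixed in Lemma 8. Until then, implied constants do not depend on $\delta$.

Each node $\alpha$ of our tree carries an open convex set $\Omega_\alpha$, a metric $g_\alpha$ on it, and a *tent* $\theta_\alpha\ge0$ that is positive exactly on $\Omega_\alpha$. At the root $o$ these are $\mathbb R^2$, $R_0^{-2}I$ and $1$. At every other node, $\Omega_\alpha$ is a bounded polygon $\{\ell>0\text{ for all }\ell\in\mathcal L_\alpha\}$. Here $\mathcal L_\alpha$ is a list of at most $C$ affine functions, and
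$$g_\alpha=\sum_{\ell\in\mathcal L_\alpha}\ell^{-2}\,\nabla\ell\otimes\nabla\ell.$$
These metrics vary slowly: a displacement of $g_\alpha(z)$-length $t<1$ changes each $\ell$ by a factor in $[1-t,1+t]$. A node is *even* or *odd* according to its generation, and the root is even.

**Children of an even node $\alpha$.** For $c\in\Omega_\alpha$, let $D_c$ be the disc about $c$ of radius $\delta$ in the constant metric $g_\alpha(c)$. Choose a maximal set of centres $c$ for which the discs $\frac1{200}D_c$ are disjoint. By slow variation, the discs $\frac1{40}D_c$ cover $\Omega_\alpha$. The discs $\Lambda D_c$ lie compactly in $\Omega_\alpha$ and have bounded multiplicity.

Let $P_c=\{|\ell_1|,|\ell_2|<1\}$ be a square centred at $c$ with inradius $\delta/20$ in the same metric. Write $c'\sim c$ if $P_{c'}$ meets $P_c$. Each $c$ has boundedly many such neighbours, and $P_c\subset D_{c'}$ for each of them. Put
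$$b_c=(1-\ell_1^2)_+(1-\ell_2^2)_+,\qquad\chi_c=b_c\Big/\Big(\sum_{c'}b_{c'}^2\Big)^{1/2}.$$
The child $\beta=(\alpha,c)$ has $\theta_\beta=\theta_\alpha\chi_c$ and $\mathcal L_\beta=\{1\pm\ell_1,1\pm\ell_2\}$.

**Children of an odd node $\beta=(\alpha,c)$.** By affine invariance, Lemma 5 applies in each $D_{c'}$. It gives affine functions $s_{c',i}$. Let $\sigma(s)=\sin(\pi(s+1)/4)$ on $[-1,1]$, extended by $0$ to the left and by $1$ to the right. Put
$$\psi_{c',i}=\sigma(s_{c',i})\,\sigma(-s_{c',i+1}).$$
On $D_{c'}$ we have $\sum_i\psi_{c',i}^2=1$, with at most two nonzero terms. A child $\gamma$ of $\beta$ is a choice of an index $i(c')$ for every $c'\sim c$. Set
$$\theta_\gamma=\theta_\beta\prod_{c'\sim c}\psi_{c',i(c')}.$$
Obtain $\mathcal L_\gamma$ by adding all the functions $1+s_{c',i(c')}$ and $1-s_{c',i(c')+1}$ to $\mathcal L_\beta$. Discard empty children.

**Basic properties.** Write $\alpha[j]$ for the set of descendants $j$ generations below $\alpha$. Then
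$$\sum_{\beta\in\alpha[j]}\theta_\beta^2=\theta_\alpha^2.$$
For a child $\beta$ of an odd node $\alpha$, we have $g_\alpha\le g_\beta$. For a child of an even node, $g_\alpha\le C\delta^2g_\beta$, and $\Omega_\beta$ has $g_\alpha$-diameter at most $\delta$. Take $\delta$ so small that $C\delta^2\le\frac1{16}$. For $\beta\in\alpha[j]$ we obtain:

(11) $g_\alpha\lesssim4^{-j}g_\beta$ on $\Omega_\beta$. If $\alpha$ is even and $j\ge1$, then $\Omega_\beta$ has $g_\alpha$-diameter $\lesssim2^{-j}$.

The logarithm of the factor introduced at a node has first and second derivatives $O(1)$ in that node's metric. Summing over ancestors with (11) gives
$$\nabla\log\theta_\alpha\otimes\nabla\log\theta_\alpha\lesssim g_\alpha,\qquad\pm D^2\log\theta_\alpha\lesssim g_\alpha.\tag{12}$$

For $u\in H^1_{\rm loc}(\Omega_\alpha)$ define
$$\mathcal E_\alpha(u)=\int\theta_\alpha^2A[\nabla u],\qquad\|u\|_\alpha^2=\int\theta_\alpha^2u^2\,A:g_\alpha,\qquad N_\alpha(u)=\mathcal E_\alpha(u)+\|u\|_\alpha^2.$$
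Let $\alpha\ne o$. If $N_\alpha(u)<\infty$, then $\theta_\alpha u\in H^1_0(\Omega_\alpha)$, since $\theta_\alpha u\in H^1$ and $\theta_\alpha u/\operatorname{dist}(\cdot,\partial\Omega_\alpha)\in L^2$. Whenever $\theta_\alpha u\in H^1_0(\Omega_\alpha)$, (2) and (12) give
$$N_\alpha(u)\asymp\mathcal E(\theta_\alpha u).\tag{13}$$

For even $\alpha$ put $G_\alpha=\delta^{-2}g_\alpha$. For odd $\alpha$ with centre $c$ put
$$G_\alpha=g_\alpha+\sum_{c'\sim c}\sum_i\mathbf 1_{\{|s_{c',i}|\le1\}}\nabla s_{c',i}\otimes\nabla s_{c',i}.$$
In both cases,
$$\sum_{\beta\in\alpha[1]}\nabla\theta_\beta\otimes\nabla\theta_\beta\lesssim\theta_\alpha^2G_\alpha,\qquad g_\alpha\le G_\alpha\lesssim g_\beta\ \text{ on }\Omega_\beta\quad(\beta\in\alpha[1]).\tag{14}$$
For the last inequality in the odd case, use the ordering property in Lemma 5. If $\Omega_\beta$ meets a channel $|s_{c',i}|\le1$, then $\mathcal L_\beta$ contains $1+s_{c',i}$ or $1-s_{c',i}$.

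By (13) and (14), and by Lemma 5(a) applied to $\theta_\alpha u$ in the odd case,
$$\sum_{\beta\in\alpha[1]}N_\beta(u)\lesssim\mathcal E_\alpha(u)+\int\theta_\alpha^2u^2\,A:G_\alpha\lesssim\begin{cases}\mathcal E_\alpha(u)+\delta^{-2}\|u\|^2_\alpha&\alpha\text{ even},\\ N_\alpha(u)&\alpha\text{ odd}.\end{cases}\tag{15}$$

**Lemma 6.** Let $\alpha$ be even and $\mathcal E_\alpha(u)<\infty$.

(a) There are constants $u_\gamma$ with $\sum_{\gamma\in\alpha[2]}N_\gamma(u-u_\gamma)\lesssim\mathcal E_\alpha(u)$.

(b) There are a function $Q$ and constant vectors $q_\omega$ such that $\mathcal E_\alpha(Q)\lesssim\mathcal E_\alpha(u)$ and
$$\|u-Q\|_\alpha^2+\sum_{\omega\in\alpha[3]}\int\theta_\omega^2A[\nabla Q-q_\omega]\lesssim\delta^2\mathcal E_\alpha(u).$$

*Proof.* Apply Lemma 5(b) in each $D_c$, obtaining $u_{c,i}$ and $\zeta_{c,i}$. By (12), $\theta_\alpha$ is comparable to a constant on $\Lambda D_c$. Bounded multiplicity and two applications of (15) give
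$$\sum_{c,i}\Big(\delta^{-2}\|\zeta_{c,i}\|_\alpha^2+\sum_{\gamma\in\alpha[2]}N_\gamma(\zeta_{c,i})\Big)\lesssim\mathcal E_\alpha(u).\tag{16}$$
If $\gamma$ is a child of $(\alpha,c)$, then $u-u_{c,i(c)}=\zeta_{c,i(c)}$ on $\Omega_\gamma$. This proves (a).

For (b), the functions $\pi_{c,i}=\chi_c^2\psi_{c,i}^2$ form a $C^{1,1}_{\rm loc}$ partition of unity of bounded multiplicity. Put $Q=\sum\pi_{c,i}u_{c,i}$. Then
$$u-Q=\sum\pi_{c,i}\zeta_{c,i},\qquad\nabla Q=-\sum\zeta_{c,i}\nabla\pi_{c,i}.$$
On each $\Omega_\gamma$, $\gamma\in\alpha[2]$, the first and second derivatives of every $\pi_{c,i}$ are $O(1)$ in the metric $g_\gamma$, by (14). So (16) bounds $\mathcal E_\alpha(Q)$ and $\|u-Q\|_\alpha$ as claimed.

For a child $\omega$ of $\gamma$, fix $z_\omega\in\Omega_\omega$ and put $q_\omega=\nabla Q(z_\omega)$. For $z\in\Omega_\omega$,
$$\nabla Q(z)-q_\omega=\sum_{c,i}\big(\nabla\pi_{c,i}(z)-\nabla\pi_{c,i}(z_\omega)\big)\big(u_{c,i}-u(z)\big).$$
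The set $\Omega_\omega$ has $g_\gamma$-diameter at most $\delta$. So each difference of gradients is $O(\delta)$ in that metric.

For a contributing centre $c$, any $s_{c,j}$ whose channel meets $\Omega_\omega$ varies by $O(\delta)$ on $\Omega_\omega$, by (14). Hence each contributing pair has $s_{c,i}(z)\ge-2$ and $s_{c,i+1}(z)\le2$. There are boundedly many such pairs, and for them $u(z)-u_{c,i}=\zeta_{c,i}(z)$. Thus
$$A[\nabla Q-q_\omega]\lesssim\delta^2\sum_{c,i}\zeta_{c,i}^2\,A:g_\gamma\quad\text{on }\Omega_\omega,$$
and (16) finishes the proof. ∎

**Martingales.** Let $M$ be a continuous positive definite matrix field. For $\alpha\ne o$ and a vector field $b$, put
$$M_\alpha=\int\theta_\alpha^2M,\qquad\langle b\rangle_\alpha=M_\alpha^{-1}\int\theta_\alpha^2Mb,$$
and let $\langle b\rangle_o=0$. Define
$$t_j^M(b;\alpha)=\sum_{\beta\in\alpha[j]}\int\theta_\beta^2M[b-\langle b\rangle_\beta].$$

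Given $z$, choose a random branch of the tree by passing from $\alpha$ to its child $\beta$ with probability $\theta_\beta^2(z)/\theta_\alpha^2(z)$. Consider the $M$-weighted $L^2$ space of vector fields depending on $z$ and the branch. In it, the averages $\langle b\rangle_\beta$ at successive generations are orthogonal projections onto increasing subspaces. In particular $t_j^M$ decreases in $j$, and
$$\sum_\alpha d_\alpha(b)\le\int M[b],\qquad\text{where }\ d_\alpha(b)=\sum_{\beta\in\alpha[1]}M_\beta[\langle b\rangle_\beta-\langle b\rangle_\alpha].\tag{17}$$

**Lemma 7.** Let $0<q<1$ and $\int M[b]<\infty$. There are numbers $a_\alpha(b)\ge0$ with $\sum_\alpha a_\alpha(b)^2\le(1-\sqrt q)^{-2}\int M[b]$ and the following property. If $t_j^M(b';\alpha)\le q^jK$ for all $j\ge0$, then
$$\Big|\int\theta_\alpha^2\,M(b-\langle b\rangle_\alpha)\cdot b'\Big|\le K^{1/2}a_\alpha(b).$$

*Proof.* Expand the pairing in martingale differences below $\alpha$. The $j$-th difference of $b'$ has squared norm at most $t_j^M(b';\alpha)$, and the remainder tends to zero. So
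$$a_\alpha(b)=\sum_{j\ge0}q^{j/2}\Big(\sum_{\beta\in\alpha[j]}d_\beta(b)\Big)^{1/2}$$
has the stated property. Minkowski's inequality and (17) bound $\sum a_\alpha(b)^2$. ∎

## 5. Expanding a function in tents

In this section $M=A$ and $f\in C_c^\infty(R_0D)$. Put $\xi_\alpha=\langle\nabla f\rangle_\alpha$. For $\alpha\ne o$, let $S_\alpha$ be the minimizer in
$$K_\alpha=\min_S\big\{\mathcal E_\alpha(S-\xi_\alpha\cdot z)+\|f-S\|_\alpha^2\big\},$$
over the Hilbert space $\{S:N_\alpha(S)<\infty\}$. At the root put $S_o=0$ and $K_o=\|f\|_o^2$. By (2) with $\ell=2R_0+z_j$, we have $K_o\lesssim\mathcal E(f)$.

**Lemma 8.** If $\delta$ is a sufficiently small absolute constant, then $\sum_\alpha K_\alpha\lesssim\mathcal E(f)$.

*Proof.* Fix $\alpha\ne o$. Write $F=f-\xi_\alpha\cdot z$, $U=S_\alpha-\xi_\alpha\cdot z$ and $t_j=t_j^A(\nabla U;\alpha)$. The Euler equation is
$$\int\theta_\alpha^2A\nabla U\cdot\nabla\phi=\int\theta_\alpha^2(F-U)\phi\,A:g_\alpha\qquad(N_\alpha(\phi)<\infty).\tag{18}$$
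We first show that $t_j$ decays geometrically.

Let $j\ge1$ be such that the nodes $\beta\in\alpha[j]$ are even. Put $u_\beta=U-\langle\nabla U\rangle_\beta\cdot z$, so that $\sum_\beta\mathcal E_\beta(u_\beta)=t_j$. Let $Q_\beta$ be given by Lemma 6(b) for $u_\beta$ at $\beta$, and put $r_\beta=u_\beta-Q_\beta$. Test (18) with $\phi=\theta_\beta^2r_\beta/\theta_\alpha^2$, and use (1) to remove the constant vector $\langle\nabla U\rangle_\beta$. This gives
$$\begin{aligned}\mathcal E_\beta(u_\beta)={}&\int\theta_\beta^2A\nabla u_\beta\cdot\nabla Q_\beta-2\int\theta_\beta^2r_\beta\,A\nabla u_\beta\cdot\nabla\log\theta_\beta\\&+\int\theta_\beta^2r_\beta\big((F-U)\,A:g_\alpha+2A\nabla U\cdot\nabla\log\theta_\alpha\big).\end{aligned}$$
Sum over $\beta$ and estimate the three terms.

* In the first, split $\nabla u_\beta$ into its projection three generations further down and the remainder. The projections have total squared norm $t_j-t_{j+3}$. The remainder is orthogonal to the vectors $q_\omega$ of Lemma 6(b). So this term is $\lesssim(t_j-t_{j+3})^{1/2}t_j^{1/2}+\delta t_j$.
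* The second is $\lesssim\delta t_j$, by (12) and Lemma 6(b).
* The third is $\lesssim2^{-j}(t_jK_\alpha)^{1/2}$, by (11), (12) and Lemma 6(b).

Now fix $\delta$ so that the terms $\delta t_j$ can be absorbed on the left. Then
$$t_j\le C(t_j-t_{j+4})+C4^{-j}K_\alpha.$$
Since $t_j$ is decreasing and $t_0\le K_\alpha$, there is an absolute $q<1$ with $t_j\lesssim q^jK_\alpha$ for all $j$.

Taking $\phi=F-U$ in (18) shows that
$$K_\alpha=\int\theta_\alpha^2A(\nabla f-\xi_\alpha)\cdot\nabla U.$$
By Lemma 7, $K_\alpha\lesssim K_\alpha^{1/2}a_\alpha(\nabla f)$. Hence $K_\alpha\lesssim a_\alpha(\nabla f)^2$, and we sum over $\alpha$. ∎

From now on $\delta$ is fixed. So the right side of (15) is $\lesssim N_\alpha(u)$ at every node.

**Proposition 9.** There are affine functions $\ell_\gamma$, indexed by the even nodes $\gamma\ne o$, such that
$$f=\sum_\gamma\theta_\gamma^2\ell_\gamma,\qquad\sum_\gamma N_\gamma(\ell_\gamma)\lesssim\mathcal E(f).$$
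The series converges in $L^2$, generation by generation.

*Proof.* Put $R_\alpha=K_\alpha+d_\alpha(\nabla f)+\sum_{\beta\in\alpha[1]}K_\beta$. By (17) and Lemma 8, $\sum R_\alpha\lesssim\mathcal E(f)$. We claim that
$$\sum_{\beta\in\alpha[1]}N_\beta(S_\beta-S_\alpha)\lesssim R_\alpha.\tag{19}$$
The triangle inequality gives $\sum_\beta\mathcal E_\beta(S_\beta-S_\alpha)\lesssim R_\alpha$. By (12), $\int|S_\beta-f|^2A[\nabla\theta_\beta]\lesssim K_\beta$. In view of (13) and (14), it remains to prove
$$\int\theta_\alpha^2|f-S_\alpha|^2A:G_\alpha\lesssim R_\alpha.\tag{20}$$

Let $\pi_\beta=\theta_\beta^2/\theta_\alpha^2$ and $S=\sum_\beta\pi_\beta S_\beta$. By Jensen's inequality and (14),
$$\int\theta_\alpha^2|f-S|^2A:G_\alpha\lesssim\sum_\beta K_\beta.$$
In particular $\|S-S_\alpha\|^2_\alpha\lesssim R_\alpha$. Since $\sum\nabla\pi_\beta=0$,
$$\nabla(S-S_\alpha)=\sum_\beta\pi_\beta\big(\nabla(S_\beta-S_\alpha)+(S_\beta-f)\nabla\log\pi_\beta\big).$$
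So Jensen's inequality and (12) give $\mathcal E_\alpha(S-S_\alpha)\lesssim R_\alpha$. The second inequality of (15), applied to $S-S_\alpha$, now yields (20). This proves (19).

Put $e_o=0$. For even $\beta$, apply Lemma 6(a) to $S_\beta-\xi_\beta\cdot z$. This gives affine functions $e_\gamma$, $\gamma\in\beta[2]$, with
$$\sum_{\gamma\in\beta[2]}N_\gamma(S_\beta-e_\gamma)\lesssim K_\beta.$$
Combining this with (19) for two consecutive generations, and with (15), we get
$$\sum_{\gamma\text{ even}}N_\gamma(S_\gamma-e_\gamma)\lesssim\mathcal E(f).\tag{21}$$
For $\gamma\in\beta[2]$ let $\ell_\gamma=e_\gamma-e_\beta$. By (15),
$$\sum_{\gamma\in\beta[2]}N_\gamma(\ell_\gamma)\lesssim K_\beta+N_\beta(S_\beta-e_\beta).$$
Summing over even $\beta$ gives the stated bound.

The partial sum of the series through generation $2n$ equals $\sum_{\gamma\in o[2n]}\theta_\gamma^2e_\gamma$. By Jensen's inequality, (11), Lemma 8 and (21), its squared $\|\cdot\|_o$-distance from $f$ is
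$$\lesssim4^{-2n}\sum_{\gamma\in o[2n]}\|f-e_\gamma\|_\gamma^2\lesssim4^{-2n}\mathcal E(f).$$
The norm $\|\cdot\|_o$ is equivalent to the $L^2$ norm, so the series converges to $f$. ∎

## 6. Proof of Theorem 3

For $s=1,2,3$ put $M^s=A+sB_\varepsilon$ and $b^s=(M^s)^{-1}v_\varepsilon$. Let $a_\alpha^s$ be the numbers of Lemma 7 for $M^s$, $b^s$ and $q=\frac12$. They depend on $\varepsilon$, and
$$\sum_\alpha(a_\alpha^s)^2\lesssim\int(A+B_\varepsilon)^{-1}[v_\varepsilon].\tag{22}$$

**Lemma 10.** Let $\alpha\ne o$ be even, and let $\ell$ be affine with $N_\alpha(\ell)=1$. Then
$$\sum_i\Big(\int\theta_\alpha^2\ell\,\mu_i\Big)^2\lesssim\mathbb E\sum_{s=1}^3(a_\alpha^s)^2.$$

*Proof.* Put $b'=\nabla\ell+2\ell\,\nabla\log\theta_\alpha$, so that $\theta_\alpha^2b'=\nabla(\theta_\alpha^2\ell)$. Define
$$X=\int\theta_\alpha^2\,v_\varepsilon\cdot b'=\sum_i\varepsilon_i\int\theta_\alpha^2\ell\,\mu_i.$$
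We must bound $\mathbb EX^2$.

*A good event.* By (12), $\int\theta_\alpha^2A[b']\lesssim1$. Let $j\ge2$ be even. Lemma 6(a), applied to $\ell$ at each node of $\alpha[j-2]$, gives constants $c_\beta$ with $\sum_{\beta\in\alpha[j]}\|\ell-c_\beta\|_\beta^2\lesssim1$. Fix $z_\beta\in\Omega_\beta$ and put $q_\beta=\nabla\ell+2c_\beta\nabla\log\theta_\alpha(z_\beta)$. Then
$$b'-q_\beta=2\ell\big(\nabla\log\theta_\alpha-\nabla\log\theta_\alpha(z_\beta)\big)+2(\ell-c_\beta)\nabla\log\theta_\alpha(z_\beta).$$
By (11) and (12),
$$\sum_{\beta\in\alpha[j]}\int\theta_\beta^2A[b'-q_\beta]\lesssim4^{-j}.$$
The vectors $q_\beta$ do not depend on $\varepsilon$, and $\mathbb EM^3\le4A$. Since $t_j$ is decreasing, $\mathbb E\,t_j^{M^3}(b';\alpha)\lesssim4^{-j}$ for every $j\ge0$.

Let $H=A_\alpha^{-1}\int\theta_\alpha^2B_\varepsilon$. This $2\times2$ matrix has nonnegative eigenvalues, and $\mathbb E\operatorname{tr}H\le2$. By Markov's inequality, there is an event $\mathcal G$ of probability at least $\frac{11}{12}$ on which
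$$\operatorname{tr}H+\sum_j2^jt_j^{M^3}(b';\alpha)\le C.$$

*Interpolation in $s$.* By (1), $\int\theta_\alpha^2Ab'=0$. Put $x=A_\alpha^{-1}\int\theta_\alpha^2v_\varepsilon$ and $y=\int\theta_\alpha^2B_\varepsilon b'$. The $M^s$-average of $b^s$ at $\alpha$ is $(I+sH)^{-1}x$. Therefore
$$\int\theta_\alpha^2M^s(b^s-\langle b^s\rangle_\alpha)\cdot b'=X-s\,y\cdot(I+sH)^{-1}x.$$
Since $t_j^{M^s}\le t_j^{M^3}$, Lemma 7 bounds the absolute value of this expression by $Ca_\alpha^s$ on $\mathcal G$, for $s=1,2,3$.

By Cramer's rule,
$$P(s)=\det(I+sH)\,\big(X-s\,y\cdot(I+sH)^{-1}x\big)$$
is a polynomial of degree at most $2$. Hence
$$X=P(0)=3P(1)-3P(2)+P(3).$$
On $\mathcal G$ the three determinants are bounded, so $X^2\lesssim\sum_s(a_\alpha^s)^2$ there.

*Khintchine's inequality.* Since $X$ is a Rademacher sum, $\mathbb EX^4\le3(\mathbb EX^2)^2$. By Cauchy–Schwarz, $\mathbb E[X^2\mathbf 1_{\mathcal G^c}]\le\frac12\mathbb EX^2$. So $\mathbb EX^2\le2\,\mathbb E[X^2\mathbf 1_{\mathcal G}]$, which proves the lemma. ∎

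For each even $\alpha\ne o$, choose an $N_\alpha$-orthonormal basis $\ell_{\alpha,1},\ell_{\alpha,2},\ell_{\alpha,3}$ of the affine functions. The tree is the same for all the $f_i$. By Proposition 9,
$$f_i=\sum_{\alpha,r}x_{i,\alpha,r}\,\theta_\alpha^2\ell_{\alpha,r},\qquad\sum_{\alpha,r}x_{i,\alpha,r}^2\lesssim\mathcal E(f_i).$$
By Lemma 10 and (22),
$$\sum_{i,\alpha,r}\Big(\int\theta_\alpha^2\ell_{\alpha,r}\,\mu_i\Big)^2\lesssim\mathbb E\int(A+B_\varepsilon)^{-1}[v_\varepsilon].$$
Cauchy–Schwarz proves Theorem 3, and with it Theorems 2 and 1. ∎

## References

[ANN] A. Andoni, A. Naor, O. Neiman, *Snowflake universality of Wasserstein spaces*, Ann. Sci. Éc. Norm. Supér. 51 (2018), 657–700.

[B] J. Bourgain, *The metrical interpretation of superreflexivity in Banach spaces*, Israel J. Math. 56 (1986), 222–230.

[BCLR] M. Basok, D. Chelkak, B. Laslier, M. Russkikh, *Harmonic functions on Tutte embeddings and linearized Monge–Ampère equation*, arXiv:2511.06587.

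[CDW] M. Cúth, M. Doucha, P. Wojtaszczyk, *On the structure of Lipschitz-free spaces*, Proc. Amer. Math. Soc. 144 (2016).

[CG] L. Caffarelli, C. Gutiérrez, *Properties of the solutions of the linearized Monge–Ampère equation*, Amer. J. Math. 119 (1997).

[CT] A. Culiuc, S. Treil, *The Carleson embedding theorem with matrix weights*, Int. Math. Res. Not. (2019).

[D] J. R. Dorronsoro, *A characterization of potential spaces*, Proc. Amer. Math. Soc. 95 (1985).

[DJT] J. Diestel, H. Jarchow, A. Tonge, *Absolutely Summing Operators*, Cambridge University Press, 1995.

[F] M. Floater, *One-to-one piecewise linear mappings over triangulations*, Math. Comp. 72 (2003).

[GO] C. Gartland, M. Ostrovskii, *Lower estimates for $L_1$-distortion of transportation cost spaces*, arXiv:2602.14852.

[KLS] R. Kannan, L. Lovász, M. Simonovits, *Isoperimetric problems for convex bodies and a localization lemma*, Discrete Comput. Geom. 13 (1995).

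[KP] T. Kochanek, E. Pernecká, *Lipschitz-free spaces over compact subsets of superreflexive spaces are weakly sequentially complete*, arXiv:1703.07896.

[M] F. Mason, *The Dunford–Pettis property for Lipschitz-free spaces over $\mathbb R^n$*, arXiv:2609.28842.

[MMV] S. Majhi, A. Mitra, Ž. Virk, *Coarse embeddings beyond doubling: persistence diagrams and multiparameter modules*, arXiv:2611.12866.

[NS] A. Naor, G. Schechtman, *Planar earthmover is not in $L_1$*, SIAM J. Comput. 37 (2007).

[Q] *Quotients of $L_1$ by subsequences of the Haar system have cotype 2*, arXiv:2609.31542.

[T] W. T. Tutte, *How to draw a graph*, Proc. London Math. Soc. 13 (1963).

[U] *A coarsely and uniformly universal Banach space with finite cotype*, arXiv:2612.09743.

[W] K.-O. Widman, *Hölder continuity of solutions of elliptic systems*, Manuscripta Math. 5 (1971).
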